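\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\PE{\mathbb{E}}
\def\F{\mathcal{F}}
\def\Eset{\mathcal{E}}
\def\Cset{\mathcal{C}}
\def\Aff{\mathcal{A}}
\def\un{\mathbf{1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[A body in Maxwellian gases]{Steady states, diffusion and linear response for a body in Maxwellian gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a rigid body which slides along an axis under a constant force and carries flat vanes, each immersed in an infinite Maxwellian ideal gas in dimension $d\geq3$. The dynamics is Newtonian, and the body is at least as heavy as a gas particle. For all densities, temperatures and forces we prove convergence to a steady state, and an invariance principle for the displacement and the heat flows. We also prove that the entropy production is positive out of equilibrium, and that the Einstein, Green--Kubo and Onsager relations hold. In particular, the cutoff on slow particles under which Boldrighini and Soloveitchik treated a driven rod is not needed when $d\geq3$.
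\end{abstract}

\maketitle

\section{Introduction and notation}

Let a body be pulled by a constant force through an infinite ideal gas, with which it interacts by elastic collisions. One expects it to acquire a limiting mean velocity, to diffuse around its mean motion, and to have a mobility given by Einstein's relation. If it touches several gases at different temperatures, like the axle and vanes of Feynman's engine \cite{PE}, one also expects a steady flow of heat. We derive these statements from Newton's equations, for flat vanes and Maxwellian gases in dimension $d\geq3$. No parameter is assumed to be small, and the only randomness is in the initial condition.

The obstacle is memory. A particle which has hit the body may hit it again, and it is also missing from the places where its free motion would have taken it. These effects vanish in limits of large mass, low density or weak coupling \cite{Holley,DGL,CD,BL,Fou}. At fixed parameters, variance bounds are known for a piston in a one-dimensional gas at equilibrium \cite{SS,ST}. Einstein's relation has been proved with a thermostat in place of the gas \cite{CELS}, and for a quantum particle weakly coupled to Bose fields \cite{DFS}. The closest work is that of Boldrighini and Soloveitchik \cite{BS1,BS2}, who obtain drift, diffusion and the Einstein relation for a driven rod in a planar gas. Their gas is in equilibrium only in the direction of motion: transverse velocities are bounded away from zero, so every particle leaves the strip swept by the rod within a fixed time. In a Maxwellian gas the slow particles create a memory with polynomial decay, which is already visible in the Vlasov description \cite{CMP}. We know of no published construction of the steady state in that case.

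We borrow several ideas. The reduction to a one-dimensional gas whose particles have lifetimes underlies \cite{BS1,PSV}. Regeneration by means of space-time cones is used for fronts and walks among independent particles in \cite{BR,HHSST}. The time-reversal identity below is of the type proved in \cite{Jar}, and our passage from it to linear response follows ideas of \cite{Gal,LR}. The main new steps are a Foster--Lyapunov inequality which controls recollisions and missing particles at any density, and an estimate showing that a slow particle is rarely hit. The latter is needed in dimension three, where the length of a regeneration cycle just fails to be square integrable by our bounds.

We now describe the model. There are $p\geq1$ reservoirs, each a copy of $\R\times\R^{d-1}$. Reservoir $j$ contains point particles of unit mass which do not interact with each other. The body has mass $M\geq1$, position $X_t\in\R$ and velocity $V_t$, and is subject to a constant force $F\in\R$. In reservoir $j$ it carries the vane $\{X_t\}\times\Sigma_j$, where $\Sigma_j\subset\R^{d-1}$ is non-empty, bounded, open and convex. We call $\R\times\Sigma_j$ the $j$th \emph{tube}. When a particle of axial velocity $v$ meets a vane, its transverse velocity is unchanged and
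\begin{equation}\label{eq:coll}
V'=\alpha V+(1-\alpha)v,\qquad v'=(1+\alpha)V-\alpha v,\qquad \alpha:=\frac{M-1}{M+1}\in[0,1).
\end{equation}

The densities $\rho_j>0$ are fixed, and $\theta:=(F,\beta_1,\dots,\beta_p)$. Under $\PP_\theta$, the gases at time $0$ are independent Poisson processes with densities $\rho_j$ and Maxwellian velocities at inverse temperatures $\beta_j>0$. Moreover $X_0=0$, and $V_0$ is independent of the gases with law $\mathcal N(0,1/(\beta_pM))$. Let $W^j_t$ be the energy given to reservoir $j$ during $[0,t]$, and set
\[
Z_t:=(X_t-X_0,W^1_t,\dots,W^{p-1}_t),\qquad
\Aff:=(\beta_pF,\beta_1-\beta_p,\dots,\beta_{p-1}-\beta_p).
\]
Equilibrium corresponds to $\Aff=0$. We write $\omega_t$ for $V_t$ together with the particles inside the tubes, each described by its reservoir, its axial position relative to $X_t$ and its axial velocity. All processes are taken right-continuous.

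In the estimates, $\theta$ ranges over an arbitrary compact set, and $a\geq1$ is a bound for $|F|/M$ on that set. The letters $C,c$ denote positive constants, uniform in $\theta$, which may change from line to line.

Section~\ref{sec:main} states the results. In Section~\ref{sec:drift} we build a Markov chain by exploring the gas around the body, and give its drift and minorisation conditions. Section~\ref{sec:cycles} deals with the moments of its regeneration cycles, from which the main theorems are deduced in Section~\ref{sec:appli}. The longer proofs are collected in Section~\ref{sec:proofs}.

\section{Steady state, diffusion and linear response}\label{sec:main}

Throughout the paper $d\geq3$ and $M\geq1$. Our first theorem holds arbitrarily far from equilibrium.

\begin{theo}\label{theo:main}
Let the initial law be absolutely continuous with respect to $\PP_\theta$.
\begin{enumerate}[(i)]
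\item As $t\to\infty$, the law of $(\omega_{t+s})_{s\geq0}$ converges in total variation to the law of a stationary process.
\item There are a vector $J(\theta)\in\R^p$ and a positive definite matrix $\Gamma(\theta)$ such that $Z_t/t\to J(\theta)$ almost surely, and $n^{-1/2}(Z_{nt}-ntJ(\theta))_{t\geq0}$ converges in law to a Brownian motion with covariance $\Gamma(\theta)$.
\item These limits do not depend on the initial law, and $J$ and $\Gamma$ are continuous in $\theta$.
\end{enumerate}
\end{theo}

\begin{theo}\label{theo:thermo}
\begin{enumerate}[(i)]
\item If $\Aff=0$ then $J=0$. Otherwise the entropy production $\langle\Aff,J(\theta)\rangle$ is strictly positive.
\item Fix $\beta_p=\beta$ and let $\Gamma_0:=\Gamma(0,\beta,\dots,\beta)$. As $\Aff\to0$,
\[
J(\theta)=\tfrac12\Gamma_0\Aff+o(|\Aff|).
\]
\end{enumerate}
\end{theo}

Both statements rely on the following finite-time facts. We call a motion \emph{regular} if it has finitely many collisions in bounded time intervals, each involving one particle, at an interior point of a vane and with non-zero relative velocity.

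\begin{prop}\label{prop:dyn}
The motion is $\PP_\theta$-almost surely well defined and regular. For each $t$, the law of $Z_t$ is weakly continuous in $\theta$, and for measurable $g\geq0$,
\begin{equation}\label{eq:FR}
\PE_\theta[g(-Z_t)]=\PE_\theta\big[g(Z_t)e^{-\langle\Aff,Z_t\rangle}\big].
\end{equation}
\end{prop}

\subsection{Examples}

{\em A driven disc.} Take $p=1$. For every $F\neq0$ the body has a non-zero drift $v(F)$ of the same sign as $F$, and it diffuses around this drift with variance $\sigma^2(F)\in(0,\infty)$. Theorem~\ref{theo:thermo}(ii) is the Einstein relation
\[
\lim_{F\to0}\frac{v(F)}{F}=\frac{\beta}{2}\,\sigma^2(0).
\]

{\em Two temperatures.} Take $p=2$ and $F=0$. Whenever $\beta_1\neq\beta_2$, heat flows at a strictly positive rate from the hotter gas to the colder one. The conductance is positive and is given by the equilibrium variance of $W^1$. This is the Green--Kubo formula in integrated form.

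{\em Several temperatures.} For any $p$, the matrix of linear response coefficients is $\Gamma_0/2$. Its symmetry is Onsager's reciprocity.

\begin{rem}
The dimension enters through the bound \eqref{eq:G} below. For a Maxwellian gas with $d=2$ the function $G$ is not integrable, and we do not treat that case.
\end{rem}

\section{A Foster--Lyapunov inequality for the explored gas}\label{sec:drift}

We reveal the gas progressively, in such a way that the unrevealed part remains Poisson. The aim is to find times at which the revealed region contains no particle and has a fixed shape.

\subsection{Tracks}

Collisions do not affect the transverse motion. By convexity, a particle which visits its tube does so during a single time interval $[t_-,t_+)$, fixed by the initial condition. We say that it is born at $t_-$ and dies at $t_+$. Its \emph{track} is $\zeta=(j,t_-,t_+,u,x)$, where $j$ is its reservoir and $t\mapsto x+ut$ is its axial motion before any collision. The tracks form a Poisson process $\Pi$ with intensity
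\[
\mu=\sum_j\delta_j\otimes dt_-\,\nu_j(d\ell)\,\varphi_j(u)\,du\,dx,\qquad \ell:=t_+-t_-,
\]
where $\varphi_j$ is the density of $\mathcal N(0,1/\beta_j)$. This measure is invariant under translations of space and time.

The lifetime $\ell$ is a chord length of $\Sigma_j$ divided by the transverse speed. Hence $\nu_j$ has a positive density on $(0,\infty)$ and depends on $\beta_j$ only by scaling. Its total mass is the flux into the tube per unit length, which is finite. A particle which stays in the tube during $[0,s]$ has transverse speed at most $\operatorname{diam}(\Sigma_j)/s$. Since $d-1\geq2$,
\begin{equation}\label{eq:G}
G(s):=\sum_j\iint\un\{t_-\leq0,\ t_+>s\}\,dt_-\,\nu_j(d\ell)\leq C(1+s)^{-2}.
\end{equation}

A living particle cannot cross its vane. Together with \eqref{eq:coll}, this gives a rule which we use repeatedly.
\begin{enumerate}
\item[\textbf{R}] The velocity of a particle on the right of the body is non-decreasing. A collision with it lowers $V$, to a value which is at least the original velocity $u$ of that particle. Symmetrically, the velocity of a particle on the left is non-increasing, and a collision with it raises $V$ to a value at most $u$.
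\end{enumerate}

\subsection{The exploration chain}

Let $K\geq1$ be a constant to be chosen; until then, $C$ and $c$ do not depend on it. For an integer $k$ put $y_k(\zeta):=x+uk-X_k$, and define
\begin{align*}
B_k(r)&:=\{\zeta:\ |x+ut-X_k|\leq r\text{ for some }t\in[k,k+1]\cap[t_-,t_+)\},\\
H_k&:=\{\zeta:\ t_-\leq k<t_+,\ |y_k(\zeta)|\leq(K+|u|)(k-t_-+2)\}.
\end{align*}
The set $H_k$ has a fixed shape as seen from the body. It serves to cover the irregular hole which the body leaves in the gas. By \eqref{eq:G},
\begin{equation}\label{eq:H}
\mu(H_0\cap\{t_+>s\})\leq CK\Big(G(s)+\int_s^\infty G\Big)\leq\frac{CK}{1+s},\qquad s\geq0.
\end{equation}

We construct increasing sets $\Eset_k$, starting from $\Eset_0:=H_0$. A particle is \emph{active} at time $k$ if its track lies in $\Eset_k$ and $t_+>k$. Let $N_k$ be the number of active particles, and let $S_k$ be the maximum of $|V_k|$ and of their original speeds $|u|$. Let $r_k$ be the least $r\in\{S_k+a,S_k+a+1,\dots\}$ such that every point of $\Pi$ in $B_k(r)\setminus\Eset_k$ has $|u|\leq r-a$. Then set
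\[
\Eset_{k+1}:=\Eset_k\cup B_k(r_k)\cup H_{k+1}.
\]
The points of $\Pi$ in $\Eset_{k+1}\setminus\Eset_k$ are said to be \emph{found at step $k$}. We write $N_k^+$ for $N_k$ plus their number. Note that no track in $\Eset_k$ is born after time $k$. Finally, let $Q_0:=0$, let $D_0\geq0$ be the least integer by which all initially active particles have died, and put
\begin{align*}
Q_{k+1}&:=(Q_k+2r_k-K)_+,\\
D_{k+1}&:=\max\big(\{0,D_k-1\}\cup\{\lceil t_+-k-1\rceil:\zeta\text{ found at step }k\}\big).
\end{align*}

We also allow more general \emph{initial states}, again with $Q_0=0$. Such a state consists of $V_0$, finitely many active particles, an integer $D_0\geq0$, and a set $\Eset_0\supset H_0$ of tracks born by time $0$. Each active particle has velocity at least its label $u$ if it is on the right, and at most $u$ if it is on the left. The active particles and the tracks of $\Eset_0\setminus H_0$ must die by time $D_0$. The other particles form a Poisson process of intensity $\mu$ outside $\Eset_0$. To define the motion from every such state, we agree that if it ceases to be regular, the particles which have touched the body so far stop interacting with it. This convention preserves \textbf{R}, and under $\PP_\theta$ it is almost surely never used.

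\begin{lemma}\label{lem:explore}
\begin{enumerate}[(i)]
\item During $[k,k+1]$ we have $|V_t|\leq r_k$, and the body meets only active particles and points of $B_k(r_k)$. Moreover
\begin{equation}\label{eq:incr}
\sup_{k\leq t\leq k+1}|Z_t-Z_k|\leq Cr_k^2(1+N_k^+).
\end{equation}
\item For $s\geq0$ and $g\geq0$,
\begin{equation}\label{eq:new}
\int_{\Eset_{k+1}\setminus\Eset_k}g(u)\un\{t_+>k+s\}\,d\mu\leq\frac{C(K+r_k)}{(1+s)^2}\sum_j\int(1+|u|)g(u)\varphi_j(u)\,du.
\end{equation}
\item If $D_k=Q_k=0$, there is no active particle and $\Eset_k\cap\{t_+>k\}=H_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By induction, a particle which is alive but not active at time $k$ has not yet collided. So, as long as $|X_t-X_k|\leq r_k$, the body meets only the particles listed, and they all have $|u|\leq r_k-a$. By \textbf{R}, $|V_t|\leq r_k-a+a(t-k)$, and hence $|X_t-X_k|$ stays below $r_k$. A colliding particle has axial speed at most $r_k$ before a collision and at most $3r_k$ after it, which gives \eqref{eq:incr}.

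(ii) Fix $(j,t_-,t_+,u)$ and consider the sections in $x$. That of $B_k(r_k)$ has length at most $2(r_k+|u|)$. If $t_-\leq k$ and $t_+>k+1$, those of $H_k$ and $H_{k+1}$ are intervals whose centres differ by at most $r_k+|u|$ and whose radii differ by $K+|u|$. If $t_->k$, that of $H_{k+1}$ has length at most $6(K+|u|)$. Now integrate over $t_-\leq k+1$ and $t_+>k+s$, using \eqref{eq:G} and the finiteness of $\nu_j$.

(iii) If $Q_k=0$ then $2(r_i+\dots+r_{k-1})\leq K(k-i)$ for every $i<k$. Also
\[
|y_k|\leq|y_i|+|u|(k-i)+r_i+\dots+r_{k-1}.
\]
Thus a track of $H_i$ with $t_+>k$ lies in $H_k$. So does such a track of $B_i(r_i)$, because it has $|y_i|\leq r_i+|u|$ and $t_-\leq i+1$. Finally, $D_k=0$ implies that all revealed particles and all tracks of $\Eset_0\setminus H_0$ are dead.
\end{proof}

Let $\F_k$ be the information revealed by time $k$. The exploration proceeds by layers of finite measure, each determined by the earlier ones; by (i), $X_{k+1}$ is known before $H_{k+1}$ is revealed. Given $\F_k$, the restriction of $\Pi$ to $\Eset_k^c$ is therefore Poisson with intensity $\mu$. In particular
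\begin{equation}\label{eq:r}
\PP(r_k>S_k+a+i\mid\F_k)\leq Ce^{-ci^2},\qquad i=0,1,\dots.
\end{equation}
Let $\sigma\leq\sigma'$ be stopping times, and let $g\geq0$ be an $\F_\sigma$-measurable function of the track. Let $U$ be the sum of $g$ over $\Pi\cap(\Eset_{\sigma'}\setminus\Eset_\sigma)$, and $\Lambda$ its $\mu$-integral over $\Eset_{\sigma'}\setminus\Eset_\sigma$. Summing over layers gives $\PE[U\mid\F_\sigma]=\PE[\Lambda\mid\F_\sigma]$. When $g$ is an indicator, the exponential supermartingale of a Poisson count gives
\begin{equation}\label{eq:poisson}
\PP(U\geq i,\ \Lambda\leq y\mid\F_\sigma)\leq(ey/i)^i,\qquad i,y>0.
\end{equation}

Let $\xi_k$ consist of $V_k$, $Q_k$, $D_k$, the active particles and the set $\Eset_k\cap\{t_+>k\}$, all read in the frame with origin $(k,X_k)$. The conditional law of $(\xi_{k+1},Z_{k+1}-Z_k)$ given $\F_k$ depends only on $\xi_k$. We write $P$ for the transition kernel of $\xi$. A state with $D=Q=0$ is called \emph{clean}. By (iii), it is determined by $V$.

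\subsection{Drift and minorisation}

The main result of this section is a drift inequality. Each active particle is weighted by its remaining lifetime, to pay for the pushes it may still give to the body.

\begin{prop}\label{prop:drift}
\begin{enumerate}[(i)]
\item For $q\geq2$ there are constants $A_q,C_q$, independent of $K$, such that
\[
\Psi_q(\xi_k):=|V_k|^q+A_q\sum_{\mathrm{active}}(1+|u|^q)\lceil t_+-k\rceil
\]
satisfies
\begin{equation}\label{eq:Psi}
P\Psi_q\leq\Psi_q-\tfrac14S^q-N+C_qK.
\end{equation}
\item For all large $K$ there are constants $A,D_\star,b$, and a set $\Cset$ on which $S,N,Q,D$ are bounded, such that $\Phi:=\Psi_2+AQ+AK(D-D_\star)_+$ satisfies
\begin{equation}\label{eq:Phi}
P\Phi\leq\Phi-\tfrac1{32}(1+S^2)+b\un_\Cset.
\end{equation}
\end{enumerate}
\end{prop}

Let $\chi$ be the law of the clean state whose velocity is uniform on $[0,1]$.

\begin{prop}\label{prop:small}
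For all large $K$ there are $m\geq1$ and $\varepsilon>0$ such that $P^{i}(\xi,\cdot)\geq\varepsilon\chi$ for all $\xi\in\Cset$ and $i\in\{m,m+1\}$.
\end{prop}

All the constants in these two statements are uniform in $\theta$. We now fix $K$ so that both hold, and let $C,c$ depend on it.

\section{Moments of the regeneration cycles}\label{sec:cycles}

\subsection{Regeneration times}

We apply the splitting construction of \cite[Chapter~5]{MT}. Whenever the chain is in $\Cset$ at a time $k$ and no attempt is in progress, start an \emph{attempt}, whose length $i\in\{m,m+1\}$ is chosen by a fair coin. At its end, declare it successful with probability $\varepsilon\,\frac{d\chi}{dP^i(\xi_k,\cdot)}(\xi_{k+i})$. The auxiliary variables are added to the filtration, and do not influence the motion. Given the past at its start, an attempt succeeds with probability $\varepsilon$, and the final state then has law $\chi$.

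Let $\tau=\tau_1<\tau_2<\cdots$ be the ends of the successful attempts, and let $\PP_\star$ denote the law of the system started from $\chi$. The process after $\tau_i$ has law $\PP_\star$, and it is independent of $\tau_i$ and $\F_{\tau_{i-1}}$. The successive cycles of $Z$ are thus stationary and one-dependent, and their lengths are independent with an aperiodic law. Every visit to $\Cset$ before $\tau$ belongs to an attempt, and the number of attempts is geometric. Summing \eqref{eq:Phi} up to $\tau$ therefore gives, for every state $\xi$,
\begin{equation}\label{eq:mean}
\PE_\xi\Big[\sum_{k<\tau}(1+S_k^2)\Big]\leq C(1+\Phi(\xi)).
\end{equation}

\begin{prop}\label{prop:tail}
For $n\geq2$,
\[
\PP_\star(\tau>n)\leq Cn^{-2}(\ln n)^{34},\qquad
\PP_\star\Big(\sup_{t\leq\tau}|Z_t|>n\Big)\leq Cn^{-2}(\ln n)^{C}.
\]
\end{prop}

We may now define
\[
J:=\frac{\PE_\star Z_\tau}{\PE_\star\tau},\qquad Y_i:=Z_{\tau_{i+1}}-Z_{\tau_i}-(\tau_{i+1}-\tau_i)J,\qquad Y^\star:=\sup_{t\leq\tau}|Z_t-tJ|.
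\]
The $Y_i$ are centred, and $Y^\star$ has a bounded moment of order $3/2$ under $\PP_\star$. The von Bahr--Esseen and Doob inequalities, applied to the even and odd cycles separately, yield
\begin{equation}\label{eq:window}
\PE_\star\sup_{t\leq w}|Z_t-tJ|\leq Cw^{2/3},\qquad w\geq1.
\end{equation}

\subsection{Second moments}

Proposition~\ref{prop:tail} falls just short of a second moment. A long cycle, however, is typically caused by one particle with a long life. We show that this particle is rarely hit, so that the currents keep their usual values during the cycle. Centring therefore improves the tail.

\begin{prop}\label{prop:second}
For $y\geq2$, $\PP_\star(Y^\star>y)\leq Cy^{-2}(\ln y)^{-2}$. In particular $(Y^\star)^2$ is integrable under $\PP_\star$, uniformly in $\theta$.
\end{prop}

By one-dependence, the limit
\[
\Gamma:=\lim_{n\to\infty}\frac{\operatorname{Cov}(Y_1+\dots+Y_n)}{n\,\PE_\star\tau}
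\]
exists and is bounded in $\theta$.

\begin{prop}\label{prop:nondeg}
The matrix $\Gamma$ is positive definite.
\end{prop}

\section{Application to the transport of mass and heat}\label{sec:appli}

We first combine the preceding estimates with standard limit theorems, and then bring in time reversal.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Under $\PP_\theta$, \eqref{eq:H} and \eqref{eq:mean} show that $\tau<\infty$ almost surely. For an integer $k$, decompose the law of $(\omega_{k+s})_{s\geq0}$ according to the last regeneration up to time $k$. By the discrete renewal theorem, this law converges in total variation to
\[
\pi:=\frac{1}{\PE_\star\tau}\sum_{i\geq0}\PP_\star\big((\omega_{i+s})_{s\geq0}\in\cdot\,,\ \tau>i\big).
\]
A change of the unit of time only changes $\theta$, so convergence also holds along the multiples of $1/i$, for every integer $i\geq1$. Hence $\pi$ is invariant under rational time shifts, and by right-continuity under all shifts. Shifts do not increase the total variation distance, so convergence holds along all real times.

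The ergodic theorem and Donsker's theorem for stationary one-dependent sequences apply to $(Y_i)$. By Proposition~\ref{prop:second}, the largest fluctuation of $Z_t-tJ$ inside any of the first $n$ cycles is $o(\sqrt n)$. A random change of time \cite{Bil} and Proposition~\ref{prop:nondeg} now give (ii) under $\PP_\theta$.

Any density with respect to $\PP_\theta$ can be approximated in $L^1$ by one which depends only on $V_0$ and on the particles that are outside the tubes after some time $k_0$. Such a density changes the law of $\xi_{k_0}$, but not the subsequent transition law. The same argument applies to it and gives the same limits.

It remains to prove continuity. We show more, namely that for $\theta_n\to\theta$ and $t_n\to\infty$,
\begin{equation}\label{eq:uclt}
t_n^{-1/2}\big(Z_{t_n}-t_nJ(\theta_n)\big)\Longrightarrow\mathcal N(0,\Gamma(\theta))\qquad\text{under }\PP_{\theta_n}.
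\end{equation}
Pass to a subsequence along which $\PE_\star\tau$ converges and $\Gamma(\theta_n)\to\Gamma'$. Under $\PP_\star$, the variables $\tau$ and $(Y^\star)^2$ are uniformly integrable. The weak law of large numbers and the invariance principle therefore hold for the triangular array of cycles. (Truncate at a fixed level, and bound the remainder by Doob's inequality for the even and odd terms.) The contribution of the initial interval $[0,\tau]$ is tight, by \eqref{eq:H}--\eqref{eq:r} and \eqref{eq:mean}. This gives \eqref{eq:uclt} with $\Gamma'$ in place of $\Gamma(\theta)$, for every choice of $t_n\to\infty$.

By Proposition~\ref{prop:dyn}, if $t_n$ grows slowly enough then $t_n^{-1/2}(Z_{t_n}-t_nJ(\theta))$ converges to $\mathcal N(0,\Gamma(\theta))$ under $\PP_{\theta_n}$. Comparing the two limits gives $\Gamma'=\Gamma(\theta)$ and $J(\theta_n)\to J(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:thermo}]
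(i) If $\Aff=0$, then $Z_t$ is symmetric by \eqref{eq:FR}, so $J=0$. In general \eqref{eq:FR} gives $\PE_\theta e^{-\langle\Aff,Z_t\rangle}=1$, whence
\[
\PP_\theta\big(\langle\Aff,Z_t\rangle<-\sqrt t\,\big)\leq e^{-\sqrt t}.
\]
If $\Aff\neq0$ and $\langle\Aff,J\rangle\leq0$, this contradicts the central limit theorem, because $\langle\Aff,\Gamma\Aff\rangle>0$.

(ii) Let $\Aff\to0$ through non-zero values, and put $t:=(|\Aff|+|J|)^{-2}$. By continuity of $J$, $t\to\infty$. Along a subsequence, $\sqrt t\,J\to j$ and $\sqrt t\,\Aff\to\eta$. By \eqref{eq:uclt}, $Z_t/\sqrt t$ converges in law to $\mathcal N(j,\Gamma_0)$; let $h$ be the density of this law. Passing to the limit in \eqref{eq:FR}, for continuous functions of $Z_t/\sqrt t$ with compact support, gives $h(-z)=h(z)e^{-\langle\eta,z\rangle}$. On the other hand,
\[
h(-z)/h(z)=e^{-2\langle\Gamma_0^{-1}j,z\rangle}.
\]
Thus $j=\Gamma_0\eta/2$. We have shown that $|J-\Gamma_0\Aff/2|=o(|\Aff|+|J|)$, and the result follows.
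\end{proof}

\section{Appendix: Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:dyn}}

Fix $t$. Let $\mathcal K_R$ be the set of one-particle initial data whose free motion meets $[-R,R]\times\Sigma_j$ during $[0,t]$. It has finite intensity. Keep only the particles of $\mathcal K_R$. Between their births and deaths we have a finite Hamiltonian system with elastic reflections. Such a system has a regular motion for Lebesgue almost all data, and its flow preserves Lebesgue measure (see \cite{MPPP}). In particular, collisions do not accumulate, because the Liouville flux through a bounded part of the collision surface is finite.

The largest original axial speed in $\mathcal K_R$ is almost surely $o(R)$. By \textbf{R}, so is $\sup_{s\leq t}|V_s|$. For large $R$ the body thus stays in $(-R,R)$, and the finite system gives the motion of the infinite one. The probability that a given $R$ suffices tends to one uniformly in $\theta$. The law of the data in $\mathcal K_R$ is continuous in total variation with respect to the $\beta_j$. A regular motion with no collision at time $t$ depends continuously on $F$. This proves the continuity of the law of $Z_t$.

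For \eqref{eq:FR}, distribute $X_0$ according to Lebesgue measure. Consider the set of data $(X_0,V_0,\text{particles in }\mathcal K_R)$ for which the body stays in $(-R,R)$. Let $\mathcal T$ be the flow over time $t$, followed by the reversal of all velocities. The outgoing line of a deflected particle meets $[-R,R]\times\Sigma_j$ at its last collision. Hence $\mathcal T$ maps this set onto itself, and it is an involution preserving Lebesgue measure. For given particle numbers, $\mathcal T$ multiplies the initial density by the exponential of
\[
-\beta_p\tfrac M2(V_t^2-V_0^2)-\sum_{j=1}^p\beta_jW^j_t=-\langle\Aff,Z_t\rangle,
\]
where the equality is conservation of energy. Also $Z_t\circ\mathcal T=-Z_t$. The functions
\[
g(-Z_t)\un\{X_0\in[0,1]\}\qquad\text{and}\qquad g(Z_t)e^{-\langle\Aff,Z_t\rangle}\un\{X_t\in[0,1]\}
\]
therefore have the same integral over this set. Let $R\to\infty$, and integrate out $X_0$ by translation invariance. \qed

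\subsection{Proof of Proposition~\ref{prop:drift}}

{\bf Step 1: A fast body is slowed down.} Let $v:=|V_k|$. Let $U_k$ be the largest $|u|$ among the active particles and those found at step $k$, or $0$ if there are none. We claim that
\begin{equation}\label{eq:brake}
\PP\big(|V_{k+1}|>\max(v/2,U_k)+a\mid\F_k\big)\leq Ce^{-cv},
\end{equation}
and that $|V_{k+1}|\leq v+a$ on this event.

Suppose, say, that $V_{k+1}>\max(v/2,U_k)+a$. By \textbf{R}, $V$ exceeds $\max(v/2,U_k)$ throughout $[k,k+1]$ and has no upward jump. Hence $v/2<V_t\leq v+a$ on this interval. We may assume $v>a$. Consider the tracks with $\ell>1$ and $u\in[-1,0]$ which are born during $(k,k+1/8)$ at a position in $X_k+[v/4,v/2]$. Given $\F_k$, their number is Poisson with mean at least $cv$. Each is born on the right of the body and must be hit by time $k+1$. Its first collision lowers $V$ by at least $(1-\alpha)v/2$. The downward jumps add up to at most $3v/2$, so there are at most $3/(1-\alpha)$ such tracks. This proves \eqref{eq:brake}.

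{\bf Step 2: Proof of (i).} By \eqref{eq:new} and \eqref{eq:r}, the sums of $|u|^q$ and of $(1+|u|^q)\lceil t_+-k-1\rceil$ over the points found at step $k$ have conditional means at most $C_q(K+S_k)$. Step~1 then gives
\[
\PE\big[|V_{k+1}|^q\mid\F_k\big]\leq\tfrac12|V_k|^q+C_q'\sum_{\mathrm{active}}|u|^q+C_q(K+S_k).
\]
In one step, the weight $\lceil t_+-k\rceil$ of each active particle decreases by one. With $A_q:=C_q'+1$ we obtain
\[
P\Psi_q-\Psi_q\leq-\tfrac12S^q-N+C_q(K+S),
\]
and \eqref{eq:Psi} follows.

{\bf Step 3: Proof of (ii).} By \eqref{eq:r}, $PQ-Q\leq2S+C-K\un\{Q\geq K\}$. Take $A:=C_2+2$, with $C_2$ as in \eqref{eq:Psi}. For large $K$, the drift of $\Psi_2+AQ$ is at most
\[
-\tfrac18S^2-N+(A-1)K-AK\un\{Q\geq K\}.
\]
By \eqref{eq:new}, the drift of $(D-D_\star)_+$ is at most $-\un\{D>D_\star\}+C(K+S)/D_\star$. Choose the integer $D_\star$ so large that $AKC(K+S)/D_\star\leq(1+S^2)/16$ for all $S\geq0$. Then
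\[
P\Phi-\Phi\leq-\tfrac1{16}S^2-N+(A-1)K+\tfrac1{16}-AK\big(\un\{Q\geq K\}+\un\{D>D_\star\}\big).
\]
This implies \eqref{eq:Phi} with $\Cset:=\{Q<K,\ D\leq D_\star,\ S^2/32+N\leq AK\}$. \qed

\subsection{Proof of Propositions~\ref{prop:small} and \ref{prop:nondeg}}

{\bf Step 1: Steps with a single collision.} Suppose that $D_k=0$, and put $f:=F/M$. Consider tracks of reservoir $j$ with $\ell<1/3$ which meet the free path of the body at a time $k+s$, where $s\in(1/3,2/3)$. If such a track produces the only collision of the step, then
\begin{equation}\label{eq:single}
V_{k+1}=V_k+f+(1-\alpha)(u-V_k-fs).
\end{equation}
Keep only those for which \eqref{eq:single} gives $|V_{k+1}-V_k|\geq2a$. The relative speed is then at least $a$. During its life the track therefore meets the free path only once, and there is no second collision. In the variables $(s,u)$, these tracks have intensity
\[
|u-V_k-fs|\,\varphi_j(u)\,ds\,du\int_0^{1/3}\ell\,\nu_j(d\ell).
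\]
By \eqref{eq:new}, nothing else is found in the step with probability at least $e^{-C(K+r_k)}$, where $r_k\leq C(1+|V_k|+|V_{k+1}|)$. In that case $D_{k+1}=0$, and we call the step \emph{simple}.

On the event of a simple step, $(j,s,V_{k+1})$ thus has a density which is bounded below when the velocities are bounded and $|V_{k+1}-V_k|\geq2a$. If both velocities lie in $[-3a-1,3a+1]$, then $r_k\leq r_\star$, a constant independent of $K$. We require $K\geq2r_\star+1$.

{\bf Step 2: Minorisation.} Start in $\Cset$. With probability bounded below, nothing is found during the first $D_\star$ steps. Then $D=0$, while $V$ and $Q$ are bounded. One of the intervals $\pm[3a,3a+1]$ is at distance at least $2a$ from $V$. Go there by a simple step, and from there to $[0,1]$ by another. Continue with simple steps, alternating between $[3a,3a+1]$ and $[0,1]$. Each of these later steps replaces $Q$ by at most $(Q-1)_+$. After a fixed number of them the state is clean, and $V$ has a density bounded below on $[0,1]$. This defines $m$. For $m+1$, begin with $D_\star+1$ steps in which nothing is found.

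{\bf Step 3: Non-degeneracy.} This step uses Proposition~\ref{prop:second}, whose proof does not depend on it. Let $\eta=(\eta_0,\dots,\eta_{p-1})\neq0$. Given the whole chain $\xi$ and the auxiliary variables, the times $\tau_i$ are fixed and the increments $Z_{k+1}-Z_k$ are independent. So $\operatorname{Var}\langle\eta,Y_1+\dots+Y_n\rangle$ is at least $n$ times the mean conditional variance of the first increment of a cycle.

With positive probability, this increment joins clean states with velocities $V_k\in[0,1]$ and $V_{k+1}\in[3a,3a+1]$. Its conditional law then has a component coming from simple steps, in which $(j,s)$ has a positive density. For such a step,
\[
X_{k+1}-X_k=V_k+f/2+(V_{k+1}-V_k-f)(1-s),
\]
and reservoir $j$ receives the energy $F(X_{k+1}-X_k)-\frac M2(V_{k+1}^2-V_k^2)$, which is almost surely non-zero. Suppose that $\langle\eta,Z_{k+1}-Z_k\rangle$ were conditionally constant. Taking $j=p$ and varying $s$ would give $\eta_0=0$. Comparing $j<p$ with $j=p$ would then give $\eta_j=0$. Hence $\langle\eta,\Gamma\eta\rangle>0$. \qed

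\subsection{Proof of Proposition~\ref{prop:tail}}\label{ssec:tail}

We work under $\PP_\star$, with $n$ large and $\lambda:=\ln n$. An event is \emph{negligible} if its probability is at most $Ce^{-c\lambda^2}$.

{\bf Step 1: Crude bounds.} For a large constant $C_0$, define the $\F_k$-measurable event
\[
\Omega_k:=\{r_i+N_i^++S_{i+1}\leq C_0\lambda^2\text{ for all }i<k\}.
\]
We claim that $\Omega_n^c$ is negligible. Suppose that $|V_i|\leq4\lambda^2$ and that all active particles have $|u|\leq\lambda^2$. By \eqref{eq:new} and \eqref{eq:r}, outside a negligible event $r_i\leq5\lambda^2$ and all points found at step $i$ have $|u|\leq\lambda^2$. Outside a further negligible event $|V_{i+1}|\leq4\lambda^2$: use \textbf{R} if $|V_i|\leq3\lambda^2$, and \eqref{eq:brake} otherwise. This controls $r_i$ and $S_{i+1}$ by induction. As long as all the radii are at most $5\lambda^2$, \eqref{eq:new} gives $\mu((\Eset_{i+1}\setminus\Eset_0)\cap\{t_+>i\})\leq C\lambda^2$. Then \eqref{eq:poisson} controls $N_i^+$, and the claim follows.

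By \eqref{eq:incr}, on $\Omega_n$ the process $Z$ moves by at most $C\lambda^6$ in each step before time $n$.

{\bf Step 2: A long cycle needs a long-lived particle.} For an integer $1\leq L\leq n\lambda^{-17}$, let
\[
T:=\inf\{k:D_k>L\},\qquad n_1:=\lceil L\lambda^{16}\rceil.
\]
By \eqref{eq:new}, \eqref{eq:r} and \eqref{eq:mean},
\begin{equation}\label{eq:T}
\PP_\star(T\leq\tau)\leq CL^{-2}\,\PE_\star\sum_{k<\tau}(K+r_k)\leq CL^{-2}.
\end{equation}
We claim that
\begin{equation}\label{eq:short}
\{\tau\wedge T>n_1\}\text{ is negligible.}
\end{equation}

Let $\Delta_k:=\min\{\Phi(\xi_{k+1})-\Phi(\xi_k),L\lambda^7\}$. On $\Omega_k$ we have $\Delta_k\geq-C\lambda^6$. With \eqref{eq:Phi}, this gives $\PE[|\Delta_k|\mid\F_k]\leq\lambda^7$, and so $\PE[\Delta_k^2\mid\F_k]\leq L\lambda^{14}$. Put $\delta:=(64L\lambda^{14})^{-1}$. Since $e^z\leq1+z+z^2$ for $z\leq1$, the process
\[
\exp\Big(\delta\sum_{i<k}\big(\Delta_i+\tfrac1{64}-b\un_\Cset(\xi_i)\big)\Big),
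\]
stopped when $\Omega_k$ first fails, is a supermartingale.

On $\Omega_n\cap\{T>n_1\}$ no increment before $n_1$ is truncated, so $\sum_{i<n_1}\Delta_i\geq-\Phi(\xi_0)\geq-C$. Outside a negligible event there are at most $\lambda^2$ attempts before $\tau$. If also $\tau>n_1$, the supermartingale is then at least $e^{c\lambda^2}$ at time $n_1$. Markov's inequality proves \eqref{eq:short}.

Taking $L=\lfloor n\lambda^{-17}\rfloor$ in \eqref{eq:T} and \eqref{eq:short} gives the first bound of the proposition. The second follows from the first and Step~1. \qed

\subsection{Proof of Proposition~\ref{prop:second}}

We keep the notation of Section~\ref{ssec:tail}. It is enough to prove that
\begin{equation}\label{eq:goal}
\PP_\star\Big(\sup_{t\leq\tau\wedge n}|Z_t-tJ|>n\lambda^{-19}\Big)\leq Cn^{-2}.
\end{equation}
Indeed, for large $y$ take $n=\lceil y(\ln y)^{18}\rceil$. Then $n\lambda^{-19}\leq y$, and $\PP_\star(\tau>n)\leq Cy^{-2}(\ln y)^{-2}$ by Proposition~\ref{prop:tail}.

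{\bf Step 1: Reduction to one exceptional particle.} Take $L:=\lfloor n\lambda^{-43}\rfloor$. On $\Omega_n$, $Z_t-tJ$ moves by at most $\lambda^7$ per step, and hence by at most $Cn\lambda^{-20}$ up to time $n_1+L$. By \eqref{eq:short}, we may therefore restrict the event in \eqref{eq:goal} to $\Omega_n\cap\{T\leq\tau\wedge n_1\}$.

We discard two further events. By \eqref{eq:poisson}, the probability that $\Omega_n$ holds and two tracks with $t_+>k+L$ are found in one step $k<n$ is at most $Cn\lambda^4L^{-4}$. As in \eqref{eq:T}, the probability that such a track with $|u|>\lambda^{1/8}$ is found before $\tau$ is at most $CL^{-2}\exp(-c\lambda^{1/4})$. Both bounds are $O(n^{-2})$.

We are left with an $\F_T$-measurable event of probability at most $Cn^{-2}\lambda^{86}$, on which $\Omega_T$ holds and the particles active at time $T$ all die by $T':=T+L$, with one exception $\zeta^\star$. Its original speed is at most $\lambda^{1/8}$. From now on, $\PP$ and $\PE$ are conditional on $\F_T$, on this event. We assume that $\zeta^\star$ is on the right of the body; the other case is symmetric.

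Cut $[T',n]$ into windows $[k,k+w]$, leaving a remainder shorter than $w$. Put $R_k:=|Z_{k+w}-Z_k-wJ|$. We shall show that if $w$ is the integer part of a large enough power of $\lambda$, then
\begin{equation}\label{eq:sum}
\PE\Big[\un_{\Omega_n}\sum_{\mathrm{windows}}R_k\Big]\leq Cn\lambda^{-105}.
\end{equation}
The sum then exceeds $n\lambda^{-19}/2$ on $\Omega_n$ with conditional probability at most $C\lambda^{-86}$. Fluctuations inside a window or the remainder are at most $w\lambda^7$, so \eqref{eq:goal} follows.

We record two bounds for $T'\leq k\leq n$ and $s\geq1$. By \eqref{eq:H} and \eqref{eq:new},
\begin{equation}\label{eq:hole}
\mu(\Eset_k\cap\{t_+>k+s\})\leq C\lambda^2/s\qquad\text{on }\Omega_k.
\end{equation}
Let $\Omega_{k,s}$ be the part of $\Omega_k$ on which all particles active at time $k$, other than $\zeta^\star$, die by time $k+s$. By \eqref{eq:hole} and \eqref{eq:poisson},
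\begin{equation}\label{eq:others}
\PP(\Omega_k\setminus\Omega_{k,s})\leq C\lambda^2/s.
\end{equation}

{\bf Step 2: A nearby particle can be knocked away.} Let $\kappa:=\lambda^{1/4}$, which exceeds $a$ for large $n$. Call $k\geq T'$ a \emph{trial} if $S_k\leq\kappa$, $N_k\leq\kappa$, and $\zeta^\star$ lives beyond $k+1$, is within distance $2\kappa$ of the body at time $k$, and has velocity at most $\kappa$ at that time. We show that at a trial, with conditional probability at least $e^{-C\kappa^3}$, the velocity of $\zeta^\star$ exceeds $\kappa$ at time $k+1$.

Call a track a \emph{bullet} if $\ell>1$, $u\in[13\kappa,14\kappa]$, and it is born during $(k,k+1/2)$ at a position in $X_k+[-3\kappa,-2\kappa]$. The set of bullets has measure at least $e^{-C\kappa^2}$, while $\mu(B_k(16\kappa))\leq C\kappa$. With probability at least $e^{-C\kappa^3}$, the set $B_k(16\kappa)\setminus\Eset_k$ therefore contains exactly $\lceil32\kappa+17M\rceil+1$ points, all of them bullets. On this event, \textbf{R} gives $-2\kappa\leq V_t\leq15\kappa$ during the step. The body then meets only bullets and active particles, and all the bullets are born on its left.

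Suppose that $X_{k+1}-X_k\leq3\kappa$. Each bullet then advances by at most $6\kappa$ in a time at least $1/2$. Its velocity is non-increasing, so it ends below $12\kappa$, and the bullet gives momentum at least $\kappa$ to the body. Other particles on the left can only add momentum. On the other hand, the body gains at most $16M\kappa$, and the force removes at most $M\kappa$. There are at most $\kappa$ active particles on the right, and by \eqref{eq:coll} each gains at most $32\kappa$. Conservation of momentum thus allows at most $32\kappa+17M$ bullets, a contradiction.

Hence $X_{k+1}-X_k>3\kappa$, and $\zeta^\star$ has advanced by more than $\kappa$. Its velocity is non-decreasing, so it exceeds $\kappa$ from then on, and there is no later trial. The expected number of trials is therefore at most $e^{C\kappa^3}\leq\sqrt n$.

{\bf Step 3: The exceptional particle is rarely hit.} Let $I$ be the number of steps $k\in[T',n)$ during which $\zeta^\star$ collides. We claim that for every $q\geq2$,
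\begin{equation}\label{eq:hits}
\PE[I\un_{\Omega_n}]\leq C_qn\lambda^{-q/8}.
\end{equation}
A step with such a collision is a trial, unless $r_k>\kappa$, or $N_k>\kappa$, or $\zeta^\star$ dies during it. By Step~2, it remains to count the steps with $r_k>\kappa$ or $N_k>\kappa$.

By \eqref{eq:others} we may restrict to $\Omega_{T',\sqrt n}$, and we condition on $\F_{T'}$. If $\zeta^\star$ lives beyond $n+1$, let it die at that time; this does not change the quantities we are counting. Then
\[
\Psi_q(\xi_{T'})\leq C_q\big(n\lambda^{q/8}+\sqrt n\,\lambda^{2q+2}\big)\leq C_qn\lambda^{q/8}.
\]
Summing \eqref{eq:Psi} and using \eqref{eq:r}, we get
\begin{equation}\label{eq:rq}
\sum_{T'\leq k<n}\PE[r_k^q\mid\F_{T'}]\leq C_qn\lambda^{q/8}.
\end{equation}
Since $\kappa^q=\lambda^{q/4}$, this bounds the number of steps with $r_k>\kappa$ as required.

For $k\geq T'+\sqrt n$, every active particle other than $\zeta^\star$ has its track in $(\Eset_k\setminus\Eset_{T'})\cap\{t_+>k\}$. By \eqref{eq:new}, the measure $\Lambda_k$ of this set satisfies
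\[
\Lambda_k\leq C\sum_{T'\leq i<k}r_i(1+k-i)^{-2}.
\]
By Jensen's inequality, \eqref{eq:rq} also holds with $\Lambda_k$ in place of $r_k$. By \eqref{eq:poisson}, the event $\{N_k>\kappa,\ \Lambda_k\leq\kappa/10\}$ has probability at most $Ce^{-c\kappa}$. This proves \eqref{eq:hits}.

{\bf Step 4: Comparison on a window.} Fix a window $[k,k+w]$, and let $s:=\lceil\sqrt w\,\rceil$. On $\Omega_{k,s}$ define a new initial state $\xi'$ at time $k$ as follows. Delete $\zeta^\star$, set $Q=0$ and $D=s$, and take as explored set
\[
\Eset':=H_k\cup\big(\Eset_k\cap\{t_+\leq k+s\}\big).
\]
This is an initial state in the sense of Section~\ref{sec:drift}, and $\Phi(\xi')\leq\lambda^7s$.

Run a second system from $\xi'$. Its unexplored gas consists of the points of $\Pi$ outside $\Eset_k$ and of an independent Poisson process on $\Eset_k\setminus\Eset'$. By \eqref{eq:hole}, the latter is empty with probability at least $1-C\lambda^2/s$. If it is empty and $\zeta^\star$ does not collide during the window, the two systems have the same increments of $Z$ throughout the window.

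Let $\tau'$ be the time which the second system takes to regenerate. By \eqref{eq:mean}, its conditional mean is at most $C\lambda^7s$. When the two systems agree and $\Omega_n$ holds, the part of the window before $k+\tau'$ contributes at most $\lambda^7\tau'$ to $R_k$. The contribution of the rest has mean at most $Cw^{2/3}$, by \eqref{eq:window}. In every other case we use the bound $R_k\leq w\lambda^7$ on $\Omega_n$. Summing over the windows and using \eqref{eq:others}, we find
\[
\PE\Big[\un_{\Omega_n}\sum_{\mathrm{windows}}R_k\Big]\leq\frac{Cn}{w}\Big(\lambda^{14}s+w^{2/3}+\frac{w\lambda^9}{s}\Big)+w\lambda^7\,\PE[I\un_{\Omega_n}].
\]
The first term is at most $Cn\lambda^{14}w^{-1/3}$, which is at most $Cn\lambda^{-105}$ for $w=\lfloor\lambda^{360}\rfloor$. By \eqref{eq:hits} with $q$ large, so is the second. This proves \eqref{eq:sum}. \qed

\begin{thebibliography}{99}

\bibitem{BR} J.~B\'erard and A.~Ram\'irez. Fluctuations of the front in a one-dimensional model for the spread of an infection. \emph{Ann. Probab.} 44, 2016.

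\bibitem{Bil} P.~Billingsley. \emph{Convergence of Probability Measures}. Wiley, second edition, 1999.

\bibitem{BL} T.~Bodineau and P.~Le~Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440, 2026.

\bibitem{BS1} C.~Boldrighini and M.~Soloveitchik. Drift and diffusion for a mechanical system. \emph{Probab. Theory Related Fields} 103, 1995.

\bibitem{BS2} C.~Boldrighini and M.~Soloveitchik. On the Einstein relation for a mechanical system. \emph{Probab. Theory Related Fields} 107:493--515, 1997.

\bibitem{CD} P.~Calderoni and D.~D\"urr. The Smoluchowski limit for a simple mechanical model. \emph{J. Stat. Phys.} 55, 1989.

\bibitem{CMP} S.~Caprino, C.~Marchioro and M.~Pulvirenti. Approach to equilibrium in a microscopic model of friction. \emph{Comm. Math. Phys.} 264, 2006.

\bibitem{CELS} N.~Chernov, G.~Eyink, J.~Lebowitz and Ya.~Sinai. Steady-state electrical conduction in the periodic Lorentz gas. \emph{Comm. Math. Phys.} 154, 1993.

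\bibitem{DFS} W.~De~Roeck, J.~Fr\"ohlich and K.~Schnelli. Quantum diffusion with drift and the Einstein relation I. arXiv:1306.4366, 2013.

\bibitem{DGL} D.~D\"urr, S.~Goldstein and J.~Lebowitz. A mechanical model of Brownian motion. \emph{Comm. Math. Phys.} 78, 1981.

\bibitem{Fou} F.~Foug\`eres. About a nonideal Rayleigh gas mixture model. arXiv:2605.19694, 2026.

\bibitem{Gal} G.~Gallavotti. Extension of Onsager's reciprocity to large fields and the chaotic hypothesis. \emph{Phys. Rev. Lett.} 77, 1996.

\bibitem{HHSST} M.~Hil\'ario, F.~den Hollander, R.~dos Santos, V.~Sidoravicius and A.~Teixeira. Random walk on random walks. \emph{Electron. J. Probab.} 20, 2015.

\bibitem{Holley} R.~Holley. The motion of a heavy particle in an infinite one dimensional gas of hard spheres. \emph{Z. Wahrsch. Verw. Gebiete} 17, 1971.

\bibitem{Jar} C.~Jarzynski. Hamiltonian derivation of a detailed fluctuation theorem. \emph{J. Stat. Phys.} 98, 2000.

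\bibitem{LR} J.~Lebowitz and H.~Rost. The Einstein relation for the displacement of a test particle in a random environment. \emph{Stochastic Process. Appl.} 54, 1994.

\bibitem{MPPP} C.~Marchioro, A.~Pellegrinotti, E.~Presutti and M.~Pulvirenti. On the dynamics of particles in a bounded region: a measure theoretical approach. \emph{J. Math. Phys.} 17, 1976.

\bibitem{MT} S.~Meyn and R.~Tweedie. \emph{Markov Chains and Stochastic Stability}. Springer, 1993.

\bibitem{PE} J.~Parrondo and P.~Espa\~nol. Criticism of Feynman's analysis of the ratchet as an engine. \emph{Amer. J. Phys.} 64, 1996.

\bibitem{PSV} A.~Pellegrinotti, V.~Sidoravicius and M.~E.~Vares. Stationary state and diffusion for a charged particle in a one-dimensional medium with lifetimes. \emph{Theory Probab. Appl.} 44, 2000.

\bibitem{SS} Ya.~Sinai and M.~Soloveichik. One-dimensional classical massive particle in the ideal gas. \emph{Comm. Math. Phys.} 104, 1986.

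\bibitem{ST} D.~Sz\'asz and B.~T\'oth. Bounds for the limiting variance of the ``heavy particle'' in $\R^1$. \emph{Comm. Math. Phys.} 104, 1986.

\end{thebibliography}

\end{document}
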